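# Sampling edge-colourings of every graph with (1+o(1))Δ colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kempe-chain flip dynamics on proper $q$-edge-colourings mixes in polynomial time on every simple graph of maximum degree $\Delta$ whenever $q\ge\Delta+C\Delta^{14/15}$. For fixed $\alpha>0$, large $\Delta$ and $q\ge(1+\alpha)\Delta$, its relaxation time is linear in the number of edges, which is optimal. This gives a polynomial-time sampler and an FPRAS with an asymptotically optimal number of colours. Previous algorithms for general graphs needed $2\Delta+3$ colours. We also show that the single-edge Glauber dynamics on $K_n$ and $K_{n,n}$ mixes in polynomial time with $(1+\alpha)n$ colours. This answers a question of Delcourt, Heinrich and Perarnau asymptotically.

## 1. Introduction

By Vizing's theorem [16], every simple graph of maximum degree $\Delta$ has a proper edge-colouring with $\Delta+1$ colours, and one can be found in polynomial time. Deciding whether $\Delta$ colours suffice is NP-complete for every $\Delta\ge3$ [12]. How many colours are needed to *sample* an edge-colouring almost uniformly, or to count edge-colourings approximately?

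### Previous results

Most work concerns the *Glauber dynamics*, which picks a uniformly random edge and colour, and recolours the edge if the result is proper.

For trees, Delcourt, Heinrich and Perarnau [6] proved polynomial mixing when $q\ge\Delta+1$. Sharper results for trees followed in [3, 17, 18].

For general graphs, Vigoda's theorem [15] gives polynomial mixing for $q\ge 11\Delta/3$. This was improved to

- $(10/3+o(1))\Delta$ by Abdolazimi, Liu and Oveis Gharan [1];
- $(2+o(1))\Delta$ by Wang, Zhang and Zhang [19];
- $2\Delta+3$ by Haqi [9].

The last two papers state their bounds in terms of the maximum degree of the line graph, which can be $2\Delta-2$. To our knowledge, $2\Delta+3$ is the best bound known for any algorithm on general graphs. The problem of sampling at Vizing's bound is raised in [7].

There is a real barrier at $2\Delta$. With $2\Delta-1$ colours the Glauber dynamics can have frozen states (see [6]). Below $2\Delta-1$ colours, weak spatial mixing fails even on trees [5], and partial colourings need not extend. This obstructs methods that require estimates under arbitrary pinnings.

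### New results

Let $G$ be a simple graph with $m\ge1$ edges and maximum degree at most $\Delta$. Let $\Omega$ be its set of proper $q$-edge-colourings. One step of the *flip dynamics* from $\sigma\in\Omega$ is as follows.

1. Choose an edge $e$ and a colour $b$ uniformly at random. If $b=\sigma(e)$, do nothing.
2. Otherwise let $P$ be the component containing $e$ in the subgraph of edges coloured $\sigma(e)$ or $b$. With probability $1/(2|P|)$, where $|P|$ counts edges, exchange the two colours on $P$.

Each two-coloured component is flipped with probability exactly $1/(2mq)$. The chain is lazy and symmetric, so the uniform distribution is stationary.

**Theorem 1.** *There is an absolute constant $C$ such that the following holds. Let $q\ge\Delta+C\Delta^{14/15}$ and $\varepsilon=(q-\Delta)/q$. Then the flip dynamics is irreducible, and its spectral gap satisfies*
$$\frac{\varepsilon^{15}}{Cm}\le \mathrm{gap}\le\frac1{2m}.$$
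*From any initial colouring it is within total variation distance $\delta$ of uniform after $O\big(\varepsilon^{-15}m(m\log q+\log(1/\delta))\big)$ steps. Throughout this range $\varepsilon^{-15}\le q$.*

There is no assumption on the girth, or on how $\Delta$ compares with the size of $G$.

**Corollary 2.** *For simple graphs and $q\ge\Delta+C\Delta^{14/15}$, there is an almost uniform sampler for proper $q$-edge-colourings, and an FPRAS for their number. Both run in time polynomial in $m$, $q$ and the inverse accuracy.*

The coefficient $1$ of $\Delta$ is best possible, since no colouring exists with fewer colours than the maximum degree.

Delcourt, Heinrich and Perarnau [6] also asked for the least number of colours with which the Glauber dynamics mixes in polynomial time on $K_{2n}$ or $K_{n,n}$. Their motivation was the sampling of 1-factorisations and Latin squares. We show that the answer is $(1+o(1))\Delta$.

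**Theorem 3.** *For every $\alpha\in(0,1]$ there is $C_\alpha$ such that, for $n\ge C_\alpha$ and $q\ge(1+\alpha)n$, the Glauber dynamics on proper $q$-edge-colourings of $K_n$ or $K_{n,n}$ is irreducible and has mixing time at most $q^{C_\alpha}$.*

### Method

We prove $\|Hf\|^2\ge\lambda\langle f,Hf\rangle$ for a Laplacian $H$ that recolours single edges at rate $1$ and flips longer two-coloured paths at rate $1/q$. This is the discrete Bochner method of Boudou, Caputo, Dai Pra and Posta [2], recently applied to sampling in [4, 8, 9, 20]. Lemma 6 extends Haqi's computation [9] from single edges to paths.

The expansion of $\|Hf\|^2$ has a positive term proportional to the number of colours available at each edge. Below $2\Delta$ colours that number can be zero. The expansion also contains squared second differences, one for each pair of commuting moves.

Our main idea is to use these second differences to pay for *creating* an available colour. In every colouring, two flips on a random triple of colours free a colour at a given edge with probability $\Omega(\varepsilon^3)$. These flips commute with all moves on other colours. Each is spread over about $q^2$ colour pairs, so the cost is small. The same device lets us cut long paths and simulate their flips by single-edge moves.

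The freeing step is a short Vizing fan, and the bookkeeping is that of multicommodity flows [14]. Errors are also absorbed into second differences by Yang [20], and a related use of commuting pairs appears in the property (T) proof of Kaluba, Kielak and Nowak [11].

## 2. Kempe paths and freeing a colour

We write $X\lesssim Y$ if $X$ is at most an absolute constant times $Y$. Put
$$s=q-\Delta,\qquad p=\frac{s^3}{16q^3}=\frac{\varepsilon^3}{16}.$$
If $q\le2\Delta$, the hypothesis of Theorem 1 gives $\varepsilon^{15}q=s^{15}/q^{14}\ge C^{15}/2^{14}$. If $q>2\Delta$, then $\varepsilon>1/2$ and $q\ge C$. So by taking $C$ large we may assume
$$p^5q\ge C_0 \tag{1}$$
for an absolute constant $C_0$ as large as we wish. In particular $s\ge26$, $s^2\ge8q$ and $\varepsilon^{-15}\le q$.

All colourings, including partial ones, are proper. Let $M_\sigma(v)$ be the set of colours missing at the vertex $v$, so $|M_\sigma(v)|\ge s$.

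A *Kempe path* of $\sigma$ is a pair of colours $\{a,b\}$ together with a component of the $\{a,b\}$-coloured subgraph that is a path with at least one edge. Let $\mathcal P(\sigma)$ be the set of Kempe paths. For $P\in\mathcal P(\sigma)$, let $\sigma^P$ be the result of exchanging the two colours on $P$. Call $P$ *short* if $|P|=1$, and *long* otherwise. Flips of short paths are exactly the legal single-edge recolourings.

For a vertex $u$ and distinct colours $a,b$, define a map $\kappa_{u,ab}$ on partial colourings. If exactly one of $a,b$ is missing at $u$, it flips the $\{a,b\}$-path ending at $u$. Otherwise it does nothing. We call $u$ its *pivot*. Three properties are immediate.

- The map $\kappa_{u,ab}$ is an involution and preserves the set of coloured edges.
- It changes only the colour classes $a$ and $b$, in a way that depends only on those classes. Hence maps with disjoint colour pairs commute.
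- If $a$ is missing at $u$ beforehand, then $b$ is missing at $u$ afterwards.

A *triple* is an ordered triple $t=(c,g,d)$ of distinct colours. Define the bijection
$$\Phi_{u,t}=\kappa_{u,gd}\circ\kappa_{u,cg}.$$
We say that $t$ *frees* $(u,v)$ in $\sigma$ if $d$ is missing at both $u$ and $v$ in $\Phi_{u,t}\sigma$. This depends only on the three colour classes of $t$.

**Lemma 4.** *Let $\sigma$ be a partial colouring and let $u\ne v$ be vertices. Let $Y$ be a set of colours such that every vertex misses at least $s-11$ colours of $Y$. Then at least $pq^3$ triples with colours in $Y$ free $(u,v)$ in $\sigma$. In particular, this holds if $Y$ omits at most $11$ colours.*

*Proof.* Note that $s-13\ge s/2$. Fix $c\in M_\sigma(u)\cap Y$, for which there are at least $s/2$ choices.

Choose $d\in (M_\sigma(v)\cap Y)\setminus\{c\}$. If $d$ is missing at $u$, put $x=u$. Otherwise let $ux$ be the edge of colour $d$ at $u$. Now choose $g\in(M_\sigma(x)\cap Y)\setminus\{c,d\}$. This gives at least $s^2/4$ pairs $(d,g)$.

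Discard $(d,g)$ if $x\ne u$ and $\kappa_{u,cg}$ flips a path whose other end is $x$. For each $g$ this discards at most one $d$, because $d=\sigma(ux)$. At least $s^2/4-q\ge s^2/8$ pairs remain.

We check that each remaining triple frees $(u,v)$. If $x=u$, all three colours are missing at $u$, and $\Phi_{u,t}$ does nothing. Suppose $x\neq u$. Since $x$ misses $g$, it is not an interior vertex of a $\{c,g\}$-path. So after $\kappa_{u,cg}$ the colour $g$ is missing at both $u$ and $x$. Then $\kappa_{u,gd}$ just recolours $ux$ from $d$ to $g$. Now $d$ is missing at $u$, and it is still missing at $v$.

The total is at least $s^3/16=pq^3$. ∎

**Lemma 5.** *Any two colourings in $\Omega$ are connected by flips of Kempe paths.*

*Proof.* Fix a colouring $\sigma^*$ that uses only the colours $1,\dots,\Delta+1$. Suppose the classes $1,\dots,j-1$ of $\sigma$ agree with those of $\sigma^*$, where $j\le\Delta+1$. Each vertex then has at most $\Delta+2-j$ edges of colour at least $j$. So it misses at least $s-2$ colours of $Y=\{j+1,\dots,q\}$.

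If an edge $uv$ has colour $j$, Lemma 4 lets us free a colour of $Y$ at $uv$ by flips within $Y$. We then recolour $uv$ with it. Repeat until class $j$ is empty, and then give colour $j$ to the edges of class $j$ of $\sigma^*$, one at a time. By induction on $j$ we reach $\sigma^*$. ∎

## 3. A Bochner inequality

We use the inner product $\langle f,f'\rangle=\sum_{\sigma\in\Omega}f(\sigma)f'(\sigma)$. For $P\in\mathcal P(\sigma)$ write $D_Pf(\sigma)=f(\sigma^P)-f(\sigma)$. Let $r_P=1$ for short $P$ and $r_P=1/q$ for long $P$. Define
$$Hf(\sigma)=-\sum_{P\in\mathcal P(\sigma)}r_P\,D_Pf(\sigma).$$
The operator $H$ is symmetric, and
$$\langle f,Hf\rangle=\tfrac12\sum_\sigma\sum_{P}r_P\,(D_Pf(\sigma))^2 .$$
By Lemma 5, its kernel consists of the constant functions.

Call $P,Q\in\mathcal P(\sigma)$ *independent* if their colour pairs are disjoint or their vertex sets are disjoint. In that case each remains a Kempe path when the other is flipped, and the flips commute. So the second difference $D_PD_Qf(\sigma)=D_QD_Pf(\sigma)$ is defined.

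For a short path $P$ on the edge $uv$, let $k_\sigma(P)=|M_\sigma(u)\cap M_\sigma(v)|$. Fix $f:\Omega\to\mathbb R$ and define
$$A=\sum_\sigma\sum_{P\text{ short}}(D_Pf(\sigma))^2,\qquad T=\sum_\sigma\sum_{P\text{ short}}k_\sigma(P)\,(D_Pf(\sigma))^2,$$
$$N_j=\sum_\sigma\sum_{P}|P|^j\,(D_Pf(\sigma))^2\quad(j=-1,0,1),\qquad S=\sum_\sigma\sum_{(P,Q)}(D_PD_Qf(\sigma))^2 .$$
In $S$, the inner sum is over ordered pairs of Kempe paths of $\sigma$ with disjoint colour pairs. Let $S'$ be the part of $S$ in which $P$ is short.

**Lemma 6.**
$$\|Hf\|^2\ \ge\ \frac T4+\frac{S'}{8q}+\frac{S}{8q^2}-3A-\frac{4N_1}{q}.$$

*Proof.* Put $z_P=r_PD_Pf(\sigma)$, so that $\|Hf\|^2=\sum_\sigma\sum_{P,Q}z_Pz_Q$.

*Independent pairs.* Fix an ordered independent pair $(P,Q)$. The colourings in which both are Kempe paths split into orbits of size four under the two flips. By direct expansion, the sum of $D_Pf\cdot D_Qf$ over an orbit equals $(D_PD_Qf)^2$, which is constant on the orbit. So independent pairs contribute
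$$\frac14\sum_\sigma\sum_{(P,Q)\text{ indep.}}r_Pr_Q(D_PD_Qf)^2\ \ge\ \frac14\max\Big\{\frac{S'}q,\frac S{q^2}\Big\}\ \ge\ \frac{S'}{8q}+\frac S{8q^2}.$$

*The remaining pairs.* A *site* of $\sigma$ is either an edge of $G$ or a pair $(v,c)$ with $c\in M_\sigma(v)$. A Kempe path $P$ *occupies* its edges. It also occupies the two sites $(v,c)$ in which $v$ is an end of $P$ and $c$ is the colour of $P$ missing at $v$. Thus $P$ occupies $|P|+2$ sites. Each site is occupied by fewer than $q$ paths, because it fixes a vertex and one colour of the path.

Let $n(P,Q)$ be the number of sites occupied by both $P$ and $Q$. If $P$ and $Q$ share a vertex $v$ and a colour $c$, then both occupy the edge of colour $c$ at $v$, or both occupy $(v,c)$. Conversely, a common site gives a common vertex and a common colour. So the remaining pairs are exactly those with $n(P,Q)\ge1$. At $\sigma$ they contribute
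$$\sum_{\text{sites }x}\Big(\sum_{P\text{ occupies }x}z_P\Big)^2-\sum_{P,Q}\big(n(P,Q)-1\big)_+\,z_Pz_Q. \tag{2}$$

In the first sum of (2), keep only the sites that are edges. For an edge $e$, write the inner sum as $X_e+Y_e$, where $X_e$ comes from short paths and $Y_e$ from long paths. We use $(X_e+Y_e)^2\ge X_e^2/2-Y_e^2$. By Cauchy–Schwarz, $Y_e^2\le q^{-1}\sum_{P\ni e}(D_Pf)^2$, and so $\sum_{\sigma,e}Y_e^2\le N_1/q$.

To bound the $X_e$ terms, fix the colours of all edges other than $e$. Suppose $k+1$ colours are possible at $e$, and let $f_0,\dots,f_k$ be the corresponding values of $f$. Then $k_\sigma(P)=k$ for the short paths on $e$, and
$$\sum_i\Big(\sum_j(f_j-f_i)\Big)^2=\frac{k+1}2\sum_{i,j}(f_j-f_i)^2 .$$
Hence $\sum_{\sigma,e}X_e^2\ge T/2$. Summed over $\sigma$, the first sum in (2) is at least $T/4-N_1/q$.

We bound the second sum in (2), summed over $\sigma$, in three parts.

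- *Both paths short.* As $G$ is simple, distinct short paths share at most one site. The terms with $P=Q$ give $2A$.
- *One short and one long.* Let $P$ recolour $uv$ from $a$ to $b$, so it occupies $uv$, $(u,b)$ and $(v,b)$. A path that occupies $uv$ and one of the other two sites has colours $\{a,b\}$, and so equals $P$. Thus a long $Q$ with $n(P,Q)\ge2$ shares exactly the sites $(u,b),(v,b)$ with $P$. These are the end sites of $Q$, and they determine $P$. So each long $Q$ has at most one such partner, and each short $P$ has at most $q$. Since $2|z_Pz_Q|\le q^{-1}((D_Pf)^2+(D_Qf)^2)$, these terms give at most $A+N_1/q$.
- *Both paths long.* Use $|z_Pz_Q|\le(z_P^2+z_Q^2)/2$ and $\sum_Qn(P,Q)\le(|P|+2)q\le2|P|q$. These terms give at most $2N_1/q$.

Adding the estimates proves the lemma. ∎

## 4. Three comparison inequalities

We now bound the negative terms in Lemma 6 by the positive ones. In each proof we write $D_Pf(\sigma)$ as a sum of other differences, apply Cauchy–Schwarz, and count how often each difference is used.

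### 4.1 Creating available colours

**Lemma 7.** $\;pqA\le3T+12S'/q$.

*Proof.* Fix an orientation of each edge. Consider all $(\sigma,P,t)$ in which $P\in\mathcal P(\sigma)$ is short, with oriented edge $uv$, and $t=(c,g,d)$ avoids the colours of $P$ and frees $(u,v)$ in $\sigma$. Put
$$\sigma_1=\kappa_{u,cg}\sigma,\qquad\sigma_2=\kappa_{u,gd}\sigma_1 .$$
Then $P$ is a Kempe path of all three colourings, and
$$D_Pf(\sigma)=D_Pf(\sigma_2)-\big[D_Pf(\sigma_1)-D_Pf(\sigma)\big]-\big[D_Pf(\sigma_2)-D_Pf(\sigma_1)\big]. \tag{3}$$
Each bracket is either zero or a second difference $D_QD_Pf(\xi)$. Here $\xi$ is $\sigma$ or $\sigma_1$ respectively, and $Q$ is the path flipped at that step.

Square (3) and sum over all $(\sigma,P,t)$. By Lemma 4, the left side is at least $pq^3A$.

A given $(\sigma_2,P)$ arises at most $q^2k_{\sigma_2}(P)$ times. Indeed, $d$ must be missing at $u$ and $v$ in $\sigma_2$, and $t$ then determines $\sigma$. For each bracket, a given $(\xi,P,Q)$ arises at most $2q$ times, because $Q$ fixes two colours of $t$ up to order. Therefore $pq^3A\le3(q^2T+4qS')$. ∎

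### 4.2 Cutting a path

**Lemma 8.** $\;N_1\lesssim \dfrac{N_0}{p}+\dfrac{S}{pq^2}$.

*Proof.* Consider all $(\sigma,P,e,t)$ in which $P\in\mathcal P(\sigma)$, $e=uv$ is an edge of $P$ with its fixed orientation, and $t=(c,g,d)$ avoids the colours of $P$ and frees $(u,v)$ in $\sigma$. By Lemma 4, the sum of $(D_Pf(\sigma))^2$ over these tuples is at least $pq^3N_1$.

Define $\sigma_1,\sigma_2$ as before, so that (3) holds. Let $a=\sigma(e)$ and let $b$ be the other colour of $P$. Starting from $\sigma_2$, apply in order
$$\kappa_{u,ad},\qquad\kappa_{u,ab},\qquad\kappa_{v,ab},\qquad\kappa_{u,db}.$$
The first step recolours $e$ with $d$. The next two flip the two pieces of $P-e$, doing nothing for a piece without edges. The last recolours $e$ with $b$. The result is $\sigma_2^P$.

So $D_Pf(\sigma)$ is a signed sum of at most four first differences $D_Qf(\xi)$ and at most two second differences $D_QD_Pf(\xi)$.

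Fix one of the four steps and a pair $(\xi,Q)$. We count the tuples that produce it. The pivot is one of the two ends of $Q$. There are at most $2q^3$ choices of $(a,b,c,g,d)$, since $Q$ fixes two of these colours up to order. The edge $e$ is then determined: it is the edge at the pivot whose colour in $\xi$ is $a$ (for the first step) or $d$ (for the others). Undoing the preceding involutions recovers $\sigma$, and hence $P$. So at most $4q^3$ tuples produce $(\xi,Q)$.

Now fix one of the two brackets in (3), and fix $(\xi,P,Q)$. There are two choices for the end $u$ of $Q$, at most two for the edge $e$ of $P$ at $u$, and at most $2q$ for $t$. These determine $\sigma$.

By Cauchy–Schwarz, $pq^3N_1\le6(16q^3N_0+16qS)$. ∎

### 4.3 Sweeping along a path

In the next inequality, only short paths contribute first differences to the right side. We flip $P$ by moving a temporarily recoloured edge along it. Each auxiliary flip is later undone, and its two contributions cancel up to second differences.

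**Lemma 9.** $\;N_{-1}\lesssim\dfrac A{p^2}+\dfrac S{p^3q^2}$.

*Proof.* Fix a direction for every path in $G$. Let $P\in\mathcal P(\sigma)$ have colours $a,b$, vertices $v_0,\dots,v_\ell$ and edges $e_i=v_{i-1}v_i$.

**Step 1: intermediate colourings.** For $1\le i\le\ell$, obtain the partial colouring $\tau_i$ from $\sigma$ by exchanging $a$ and $b$ on $e_1,\dots,e_{i-1}$ and uncolouring $e_i$. Put $\tau_0=\sigma$ and $\tau_{\ell+1}=\sigma^P$. We will use the following observation.

> (R) For $1\le i\le\ell$, the partial colouring $\tau_i$ and the colours $a,b$ determine $(\sigma,P)$ up to four choices.

Indeed, $P$ consists of the uncoloured edge and the $\{a,b\}$-components of its two ends. The colouring $\sigma$ agrees with $\tau_i$ off $P$ and alternates on $P$.

Choose random triples $t_1,t_1',t_2,t_2',\dots,t_\ell,t_\ell'$ in this order. Each of $t_i,t_i'$ is uniform among the triples that free $(v_i,v_{i-1})$ in $\sigma$ and that avoid $a$, $b$ and the colours of the (up to) three preceding triples. At most $11$ colours are excluded each time. By Lemma 4,
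$$\text{any }k\text{ specified triples take given values with probability at most }(pq^3)^{-k}. \tag{4}$$

Let $\Phi_i=\Phi_{v_i,t_i}$. Let $\Psi_i$ be the operation that applies $\Phi_i$ and then gives $e_i$ the last colour of $t_i$. It yields a proper colouring from any partial colouring whose three $t_i$-classes agree with those of $\sigma$. The result does not depend on the previous colour of $e_i$. If that colour is $a$ or $b$, then $\Psi_i$ acts as a product of three maps $\kappa$ with pivot $v_i$, and the last of them flips a short path.

Define $\Psi_i'$ in the same way from $t_i'$. Let $\Psi_0$ and $\Psi_{\ell+1}$ be the identity. Put
$$Z_i=\Psi_i\tau_i\in\Omega\quad(0\le i\le\ell+1),\qquad Z_i'=\Psi_i'\tau_i\in\Omega\quad(1\le i\le \ell).$$

The operations $\Psi_i$ and $\Psi_{i+1}$ commute, because their triples are disjoint. Also, $\tau_i$ and $\tau_{i+1}$ differ only on those of $e_i,e_{i+1}$ that exist. Hence
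$$\Psi_{i+1}Z_i=\Psi_iZ_{i+1}\qquad(0\le i\le\ell). \tag{5}$$
For $F:\Omega\to\mathbb R$, write $\partial_iF=F\circ\Psi_i-F$ and $\partial'_iF=F\circ\Psi'_i-F$. Then (5) gives
$$F(Z_{i+1})-F(Z_i)=\partial_{i+1}F(Z_i)-\partial_iF(Z_{i+1}). \tag{6}$$
The same identity holds with primes on the objects of index $i$, or on those of index $i+1$. This is because $t'_i$ is disjoint from $t_{i+1}$, and $t_i$ is disjoint from $t'_{i+1}$.

**Step 2: the decomposition.** Summing (6) with $F=f$ gives
$$D_Pf(\sigma)=\sum_{i=1}^\ell\big[\partial_if(Z_{i-1})-\partial_if(Z_{i+1})\big].$$
Write $\partial_if=\gamma_i+h_i$, where
$$\gamma_i=f\circ\Psi_i-f\circ\Phi_i,\qquad h_i=f\circ\Phi_i-f .$$
Each of $\gamma_i(Z_{i-1})$ and $\gamma_i(Z_{i+1})$ is a first difference $D_Qf(\xi)$ with $Q$ short.

For $h_i$, apply (6) from $Z_{i-1}$ to $Z_i'$, and then from $Z_i'$ to $Z_{i+1}$:
$$h_i(Z_{i+1})-h_i(Z_{i-1})=\partial_i'h_i(Z_{i-1})-\partial_{i-1}h_i(Z_i')+\partial_{i+1}h_i(Z_i')-\partial_i'h_i(Z_{i+1}). \tag{7}$$
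Terms containing $\partial_0$ or $\partial_{\ell+1}$ vanish. Every other term on the right has the form $h_i(\Psi Z)-h_i(Z)$, where the triple of $\Psi$ is $t_i'$, $t_{i-1}$ or $t_{i+1}$. All three are disjoint from $t_i$.

Write the action of $\Psi$ on $Z$ as $\kappa_3\kappa_2\kappa_1$, and write $\Phi_i=\lambda_2\lambda_1$, in terms of the basic involutions. Each $\kappa_x$ has colours disjoint from those of each $\lambda_y$, so they commute. Telescoping over $x$ and $y$ expresses $h_i(\Psi Z)-h_i(Z)$ as a sum of six terms. The term $(x,y)$ is either zero or $D_QD_{Q'}f(\xi)$, where
$$\xi=\lambda_{y-1}\cdots\lambda_1\,\kappa_{x-1}\cdots\kappa_1Z,$$
and $Q,Q'$ are the paths of $\xi$ flipped by $\kappa_x,\lambda_y$.

So for each $i$ we have at most $2$ first differences along short paths, and at most $24$ second differences of the kind counted in $S$. By Cauchy–Schwarz,
$$\frac{(D_Pf(\sigma))^2}{\ell}\le26\sum_{i=1}^\ell\ \sum_{\text{terms for }i}(\text{term})^2 . \tag{8}$$
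Take expectations and sum over $(\sigma,P)$. The left side becomes $N_{-1}$.

**Step 3: counting.** Each term is built from a colouring $Z$ of some index $j$ and an operation $\Psi$ of index $j\pm1\in\{1,\dots,\ell\}$. For first differences, $\Psi=\Psi_i$. Second differences also involve $\Phi_i$. Call $Z$ *extreme* if $j\in\{0,\ell+1\}$. The *type* of a term records which of the $26$ terms it is, and whether $Z$ is extreme.

A term of a given type is determined by $(\sigma,P,i)$ and by $k$ of the random triples. These are the triple of $\Psi$, the triple of $Z$ unless $Z$ is extreme, and, for second differences, $t_i$. Thus $k\le2$ for first differences and $k\le3$ for second differences.

Fix a type and a target, which is a pair $(\xi,Q)$ or a triple $(\xi,Q,Q')$. We count the choices of $(\sigma,P,i)$ and of the $k$ triples that produce this target.

First choose $a$, $b$ and the $k$ triples, which makes $3k+2$ colours in all. For a first difference the target fixes two of them, up to $O(1)$ choices. For a second difference it fixes four. So there are $O(q^{3k})$ or $O(q^{3k-2})$ choices respectively.

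Only $O(1)$ further choices remain, as follows.

1. The pivot of $\Psi$ is an end of $Q$. For second differences, the pivot of $\Phi_i$ is an end of $Q'$. Once these are chosen, undoing the involutions that led to $\xi$ recovers $Z$.
2. If $Z$ is extreme, then $P$ is the $\{a,b\}$-component of $Z$ through the pivot of $\Psi$, and $\sigma\in\{Z,Z^P\}$.
3. Otherwise, the edge $e_{j\pm1}$ belonging to $\Psi$ is one of at most two edges at its pivot that are coloured $a$ or $b$ in $Z$. The edge $e_j$ is adjacent to it and carries the last colour of the triple of $Z$. This leaves $O(1)$ choices for $e_j$ and its end $v_j$. Uncolouring $e_j$ and inverting the map $\Phi$ used to form $Z$ recovers $\tau_j$. Now apply (R).
4. Finally, $i$ is determined by $P$ and the pivot $v_i$.

By (4), the total coefficient of each $(D_Qf(\xi))^2$ in the summed form of (8) is $O(p^{-2})$. The total coefficient of each $(D_QD_{Q'}f(\xi))^2$ is $O(p^{-3}q^{-2})$. This proves the lemma. ∎

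## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By Cauchy–Schwarz, $N_0\le\sqrt{N_1N_{-1}}$. Insert this in Lemma 8, and use the AM–GM inequality to absorb $N_1/2$ into the left side. With Lemma 9 this gives
$$N_1\lesssim\frac{N_{-1}}{p^2}+\frac S{pq^2}\lesssim\frac A{p^4}+\frac S{p^5q^2}.$$
Put $B=pqA+S/q^2$. Then
$$A+\frac{N_1}q\lesssim\frac{B}{p^5q}. \tag{9}$$
Lemma 7 gives $T/4+S'/(8q)\ge pqA/96$. So by Lemma 6, (9) and (1), with $C_0$ large enough,
$$\|Hf\|^2\ge\frac B{96}-3A-\frac{4N_1}q\ge\frac B{100}.$$
On the other hand, $\langle f,Hf\rangle\le A+N_1/q$. Using (9) again, we obtain
$$p^5q\,\langle f,Hf\rangle\lesssim\|Hf\|^2\qquad\text{for every }f .$$
Applied to eigenfunctions, this shows that every nonzero eigenvalue of $H$ is at least a constant times $p^5q$. The kernel of $H$ consists of the constants. Hence
$$p^5q\,\|f\|^2\lesssim\langle f,Hf\rangle\le N_0\qquad\text{whenever }\textstyle\sum_\sigma f(\sigma)=0. \tag{10}$$

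Let $\Pi$ be the transition matrix of the flip dynamics. It flips each Kempe path with probability $1/(2mq)$, so $\langle f,(I-\Pi)f\rangle\ge N_0/(4mq)$. By (10), its gap is at least a constant times $p^5/m$. This is the claimed lower bound, after enlarging $C$ if necessary.

For the upper bound, take the indicator of the event $\sigma(e)=1$ for a fixed edge $e$. Under the uniform distribution its variance is $\frac1q\cdot\frac{q-1}q$, and its Dirichlet form is $\frac1q\cdot\frac{q-1}{2mq}$. The ratio is $1/(2m)$.

Finally, a lazy symmetric chain is within distance $\delta$ of uniform after $\lceil\mathrm{gap}^{-1}\log(|\Omega|/\delta)\rceil$ steps [13, Chapter 12], and $|\Omega|\le q^m$. ∎

*Proof of Corollary 2.* To sample, run the flip dynamics from a Vizing colouring.

To count, order the edges. Let $\Omega_i$ be the set of colourings of the first $i$ edges, so $|\Omega_0|=1$ and $\Omega_m=\Omega$. If the $i$-th edge is $uv$, then
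$$\frac{|\Omega_i|}{|\Omega_{i-1}|}=\mathbb E\,|M_\sigma(u)\cap M_\sigma(v)|,$$
where $\sigma$ is uniform in $\Omega_{i-1}$. Each $\Phi_{u,t}$ permutes $\Omega_{i-1}$. So Lemma 4 gives
$$pq^3\le\sum_t\Pr\big[t\text{ frees }(u,v)\big]\le q^2\,\mathbb E\,|M_\sigma(u)\cap M_\sigma(v)| .$$
Each ratio is therefore the mean of a random variable with values in $[0,q]$, and this mean is at least $pq\ge1$.

Theorem 1 applies to every subgraph of $G$. Hence polynomially many samples estimate each ratio within a factor $1\pm\delta/(3m)$, with failure probability at most $1/(4m)$. The product of the estimates is within a factor $1\pm\delta$ of $|\Omega|$ with probability at least $3/4$. This is the standard reduction of [10]. ∎

## 6. Glauber dynamics on complete and complete bipartite graphs

Let $G$ be $K_n$ or $K_{n,n}$, and let $\Delta\in\{n-1,n\}$ be its degree. Let $q\ge(1+\alpha)n$. Every vertex misses exactly $s\ge\alpha n$ colours, and $q\le n+s$. Set
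$$\eta=\alpha^2/100,\qquad J=\lfloor\eta^{-2}\rfloor+2,\qquad K=2^{J+2}.$$
We assume that $n$ is large in terms of $\alpha$, so (10) holds. We show that in every colouring, every edge can be recoloured after a bounded number of single-edge moves.

Fix $\sigma\in\Omega$. Define $E_0=\emptyset$ and, for $j\ge0$,
$$M_j(u)=M_\sigma(u)\cup\{\sigma(e):u\in e\in E_j\},\qquad E_{j+1}=\{uv\in E(G):|M_j(u)\cap M_j(v)|\ge K\}.$$
By induction, the sets $E_j$ increase with $j$. Let $\deg_j(u)$ be the degree of $u$ in $E_j$, so $|M_j(u)|=s+\deg_j(u)$.

**Lemma 10.** $E_J=E(G)$.

*Proof.* Choose $0\le j\le\eta^{-2}$ with $|E_{j+1}\setminus E_j|\le\eta^2n^2$. For $K_n$, let $U=W=V(G)$. For $K_{n,n}$, let $U$ and $W$ be the two sides, in either order.

For a colour $c$, the vertices $u$ with $c\notin M_j(u)$ are those covered by the matching $\sigma^{-1}(c)\setminus E_j$. So $U$ and $W$ contain the same number $m_c$ of vertices $u$ with $c\in M_j(u)$. It follows that
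$$\sum_{u\in U}\sum_{c\in M_j(u)}\frac1{m_c}\le q .$$
Put $x_u=\deg_{j+1}(u)+1+K/\alpha$. For $u\in U$ we have
$$\sum_{c\in M_j(u)}m_c=\sum_{w\in W}|M_j(u)\cap M_j(w)|\le(\deg_{j+1}(u)+1)|M_j(u)|+nK\le x_u|M_j(u)|.$$
By Cauchy–Schwarz, $\sum_{c\in M_j(u)}1/m_c\ge|M_j(u)|/x_u$. Therefore
$$\sum_{u\in U}\frac{s+\deg_j(u)}{x_u}\le n+s. \tag{11}$$

By the choice of $j$, we have $\sum_{u\in U}(x_u-\deg_j(u))\le3\eta^2n^2$ for large $n$. So the set $U'=\{u\in U:x_u-\deg_j(u)\le\eta n\}$ has at least $(1-3\eta)n$ elements. For $u\in U'$, the summand in (11) is at least $1+(s-\eta n)/x_u$. Hence
$$\sum_{u\in U'}\frac1{x_u}\le\frac{s+3\eta n}{s-\eta n}.$$
Another application of Cauchy–Schwarz gives
$$\sum_{u\in U}x_u\ge(1-3\eta)^2n^2\,\frac{s-\eta n}{s+3\eta n}\ge(1-10\eta/\alpha)n^2 .$$
So $\sum_{u\in U}\deg_j(u)\ge(1-11\eta/\alpha)n^2$. The same holds for $W$, and thus
$$\sum_{w\in W}\big(q-|M_j(w)|\big)\le11\eta n^2/\alpha .$$

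Now fix any $u\in U$. If an edge $uw$ is not in $E_{j+1}$, then $q-|M_j(w)|\ge s-K\ge\alpha n/2$. So at most $22\eta n/\alpha^2\le n/4$ edges at $u$ lie outside $E_{j+1}$. Thus $|M_{j+1}(u)|\ge q-n/4$ for every vertex $u$. Any two of these sets share at least $q-n/2\ge K$ colours, so $E_{j+2}=E(G)$. ∎

Let $e$ be an edge and let $X$ be a set of colours containing $\sigma(e)$. An *$(e,X)$-plan* is a list $(e^1,c^1),\dots,(e^k,c^k)$ of distinct edges and distinct colours outside $X$, such that:

- $e^k=e$, and every other listed edge has its $\sigma$-colour in the *palette* $\{c^1,\dots,c^k\}$;
- every edge adjacent to $e^i$ with $\sigma$-colour $c^i$ appears before $e^i$ in the list.

To run the plan, give $e^i$ the colour $c^i$ for $i=1,\dots,k$. All these moves are legal if we start from any partial colouring whose palette classes agree with those of $\sigma$.

**Lemma 11.** *If $e\in E_j$, $\sigma(e)\in X$ and $|X|+2^j\le K$, then there is an $(e,X)$-plan of length less than $2^j$.*

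*Proof.* We use induction on $j$; the case $j=0$ is vacuous. Let $e=uv$, and choose $c\in(M_{j-1}(u)\cap M_{j-1}(v))\setminus X$.

If $u$ has an edge $e'$ of colour $c$, then $e'\in E_{j-1}$, and we take an $(e',X\cup\{c\})$-plan. Do the same at $v$, also excluding the palette of the first plan. The excluded sets have size at most $|X|+2^{j-1}$, so the induction hypothesis applies.

Concatenate these plans and append $(e,c)$. The listed edges are distinct, because the palettes are disjoint and the edges of colour $c$ at $u$ and $v$ are different. The length is at most $2(2^{j-1}-1)+1<2^j$. ∎

*Proof of Theorem 3.* Let $P\in\mathcal P(\sigma)$ have colours $a,b$ and edges $e_1,\dots,e_\ell$. Define $\tau_0,\dots,\tau_{\ell+1}$ as in Lemma 9. By Lemmas 10 and 11, we can choose for each $e_i$ a plan $R_i$ of length less than $2^J$ whose palette avoids $a$, $b$ and the palette of $R_{i-1}$. Here $R_0$ and $R_{\ell+1}$ are empty.

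Put $Z_i=R_i\tau_i\in\Omega$. Consecutive plans involve disjoint sets of edges and have disjoint palettes. So, as in (5), $R_{i+1}Z_i=R_iZ_{i+1}$. We can therefore pass from $Z_i$ to $Z_{i+1}$ by running $R_{i+1}$, and then reversing the run of $R_i$ that starts at $Z_{i+1}$. This joins $\sigma$ to $\sigma^P$ by at most $2^{J+1}m$ single-edge moves.

Every colouring on this route differs from some $\tau_i$ with $1\le i\le\ell$ on at most $2^{J+1}$ edges. Since $m\le q^2$, observation (R) shows that a given colouring lies on the routes of at most $q^{O_\alpha(1)}$ pairs $(\sigma,P)$. Cauchy–Schwarz along the routes gives $N_0\le q^{O_\alpha(1)}A$.

In our inner product, the Dirichlet form of the Glauber dynamics is $A/(2mq)$. By (10), its spectral gap is at least $q^{-O_\alpha(1)}$; in particular it is irreducible. It stays put with probability at least $1/q$, so all its eigenvalues are at least $-1+2/q$. Since $\log|\Omega|\le m\log q$, the mixing time is at most $q^{O_\alpha(1)}$. ∎

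## 7. What remains open

We have not optimised the constant $C$ or the exponent $14/15$, and Theorem 1 improves on $2\Delta+3$ only for large $\Delta$. The proof relies on edges typically having many available colours, which suggests that $q-\Delta\approx\sqrt\Delta$ is its natural limit. Sampling with $\Delta+O(1)$ colours remains open. It is also open whether the flip dynamics mixes in $O(m\log m)$ steps for $q\ge(1+\alpha)\Delta$.

## References

1. D. Abdolazimi, K. Liu, S. Oveis Gharan. A matrix trickle-down theorem on simplicial complexes and applications to sampling colorings. FOCS 2021; arXiv:2106.03845.
2. A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.* 232 (2006), 222–258.
3. C. Carlson, X. Chen, W. Feng, E. Vigoda. Optimal mixing for randomly sampling edge colorings on trees down to the max degree. *SIAM J. Discrete Math.* 40 (2026), 1395–1445.
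4. X. Chen, K. Liu. A spectral local-to-global principle for spin systems on graphs with girth at least five. arXiv:2608.25491.
5. Z. Chen, Y. Wang, C. Zhang, Z. Zhang. Decay of correlation for edge colorings when $q>3\Delta$. ICALP 2025; arXiv:2502.06586.
6. M. Delcourt, M. Heinrich, G. Perarnau. The Glauber dynamics for edge-colorings of trees. *Random Structures Algorithms* 57 (2020), 1050–1076.
7. L. De Meyer, F. Kardoš, A. Lagoutte, G. Perarnau. An algorithmic Vizing's theorem: toward efficient edge-coloring sampling with an optimal number of colors. arXiv:2501.11541.
8. A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545.
9. A. Haqi. Sampling line-graph colorings with constant extra colors. arXiv:2609.27440.
10. M. Jerrum, L. Valiant, V. Vazirani. Random generation of combinatorial structures from a uniform distribution. *Theoret. Comput. Sci.* 43 (1986), 169–188.
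11. M. Kaluba, D. Kielak, P. Nowak. On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\mathbb Z)$. *Ann. of Math.* 193 (2021), 539–562.
12. D. Leven, Z. Galil. NP completeness of finding the chromatic index of regular graphs. *J. Algorithms* 4 (1983), 35–44.
13. D. Levin, Y. Peres. *Markov Chains and Mixing Times*, 2nd ed. AMS, 2017.
14. A. Sinclair. Improved bounds for mixing rates of Markov chains and multicommodity flow. *Combin. Probab. Comput.* 1 (1992), 351–370.
15. E. Vigoda. Improved bounds for sampling colorings. *J. Math. Phys.* 41 (2000), 1555–1569.
16. V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. *Diskret. Analiz* 3 (1964), 25–30.
17. C. Wang, Y. Yoshida, Z. Zhang. Approximate colorwise tensorization of entropy and optimal mixing of the Wang–Swendsen–Kotecký dynamics. arXiv:2607.10119.
18. H. Wang. Optimal mixing for local edge-coloring dynamics on trees. arXiv:2610.30625.
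19. Y. Wang, C. Zhang, Z. Zhang. Sampling proper colorings on line graphs using $(1+o(1))\Delta$ colors. STOC 2024; arXiv:2307.08080.
20. X. Yang. Glauber dynamics for sampling colorings: rapid mixing above $(1+1/\mathrm e)\Delta$ via hidden hard-core models. arXiv:2611.04699.
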